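\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ess}{\sigma_{\mathrm{ess}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Witten Laplacians with Polynomial Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spectrum of the Witten Laplacian $-\Delta+|\nabla V|^2-\Delta V$ on $\RR^d$ for an arbitrary polynomial $V$ bounded from below. We first show that the essential spectrum is $[\kappa^2,\infty)$, where $\kappa=\liminf V(x)/|x|$. Thus the resolvent is compact exactly when $V$ grows faster than linearly, which solves the compactness problem of Helffer and Nier for these potentials. We then bound the eigenvalue counting function, and prove that a polynomial Gibbs measure satisfies a Poincar\'e inequality if and only if it has exponential tails, and a logarithmic Sobolev inequality if and only if it has Gaussian tails. The proofs rest on a substitute for the Euler vector field, constructed on a compactification of $\RR^d$ with normal crossings at infinity. As an illustration, we treat the Rosenbrock potentials in the plane.
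\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a real polynomial on $\RR^d$, $d\ge1$, which is bounded from below. We consider the Witten Laplacian on functions,
\[
H_V=-\Delta+|\nabla V|^2-\Delta V,
\]
that is, the nonnegative self-adjoint operator on $L^2(\RR^d)$ defined by the closure of the form $\int|\nabla u+u\nabla V|^2\,dx$, $u\in C_c^\infty(\RR^d)$. It is unitarily equivalent to the Langevin operator $L=-\Delta+2\nabla V\cdot\nabla$ on $L^2(e^{-2V}dx)$. Our aim is to locate its essential spectrum and, when the spectrum consists of eigenvalues $\lambda_1\le\lambda_2\le\dots\to\infty$, to estimate
\[
N(\lambda)=\#\{j:\lambda_j<\lambda\}.
\]

For Schr\"odinger operators with nonnegative polynomial potentials, discreteness of the spectrum and the order of $N(\lambda)$ are governed by the Fefferman--Phong theory \cite{Fe}; see also Simon \cite{Si}. That theory does not cover $H_V$. Along a valley of $V$ the function $|\nabla V|^2-\Delta V$ may tend to $-\infty$, and it is then cancelled by the kinetic energy up to much smaller terms.

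The classical sufficient condition for a compact resolvent is that $t|\nabla V|^2-\Delta V\to\infty$ for some $t<2$, see \cite{HN05}. Helffer and Nier \cite{HN03,HN05} investigated polynomial potentials by means of the maximal hypoellipticity theory of Helffer and Nourrigat \cite{HNo}. Their sufficient condition requires, roughly speaking, that no limit of translates of $V$ at infinity have a local minimum, and they treated several potentials with valleys individually. Li \cite{Li} obtained further sufficient conditions in terms of the eigenvalues of the Hessian. These works leave open the problem of characterizing the polynomials for which the resolvent is compact, or for which the Poincar\'e inequality holds.

In the opposite direction, a Poincar\'e inequality forces exponential tails \cite{GM}, a logarithmic Sobolev inequality forces Gaussian tails (Herbst's argument, see \cite{BGL}), and the decay of the volume bounds the bottom of the essential spectrum from above \cite{Br}. Converse statements are known under additional assumptions, such as $x\cdot\nabla V\ge c|x|$ at infinity \cite{BBCG} or a lower bound on the Hessian \cite{Wa,Mi}. Simple polynomials violate both assumptions.

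We show that for polynomials no additional assumption is needed. Adding a constant to $V$, we may suppose that $V\ge1$. Then
\begin{equation}\label{eq:p}
\min_{|x|=R}V(x)\sim aR^p,\qquad R\to\infty,
\end{equation}
with $a>0$ and a rational $p\ge0$, which we call the \emph{growth exponent} of $V$. It may be much smaller than the degree.

\begin{theorem}\label{thm:ess}
Let $V$ be a real polynomial on $\RR^d$, bounded from below, and set
\[
\kappa=\liminf_{|x|\to\infty}\frac{V(x)}{|x|}\in[0,\infty].
\]
Then $\kappa=\liminf_{|x|\to\infty}|\nabla V(x)|$ and
\[
\ess(H_V)=[\kappa^2,\infty),
\]
the right hand side being empty if $\kappa=\infty$. In particular, $H_V$ has compact resolvent if and only if $p>1$, if and only if $|\nabla V(x)|\to\infty$ as $|x|\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:count}
Let $V$ be as in Theorem \ref{thm:ess}, with $p>1$. There are $c,C>0$ such that, for all large $\lambda$,
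\[
c\,\lambda^{\frac{p}{2(p-1)}}\le N(\lambda)\le C\,\lambda^{\frac{dp}{2(p-1)}}.
\]
\end{theorem}

If $e^{-2V}$ is integrable, then $V$ is automatically bounded from below (Section \ref{subs:growth}). Hence the next result covers all polynomial Gibbs measures.

\begin{theorem}\label{thm:ineq}
Let $V$ be a real polynomial with $e^{-2V}\in L^1(\RR^d)$, and let $\nu$ be the probability measure proportional to $e^{-2V}dx$. In the following inequalities $f$ ranges over the real functions in $C_c^\infty(\RR^d)$.
\begin{enumerate}[(i)]
\item The Poincar\'e inequality $\operatorname{Var}_\nu(f)\le C\int|\nabla f|^2d\nu$ holds for some $C$ if and only if $p\ge1$.
\item The logarithmic Sobolev inequality
\[
\int f^2\log\frac{f^2}{\int f^2d\nu}\,d\nu\le C\int|\nabla f|^2d\nu
\]
holds for some $C$ if and only if $p\ge2$.
\item The semigroup $e^{-tL}$ is ultracontractive, that is, bounded from $L^2(\nu)$ to $L^\infty(\nu)$ for every $t>0$, if and only if $p>2$.
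\end{enumerate}
\end{theorem}

\begin{remark}
The conditions $p\ge1$ and $p\ge2$ say that $e^{\ep|x|}$, respectively $e^{\ep|x|^2}$, is $\nu$-integrable for some $\ep>0$. The new content of (i) and (ii) is their sufficiency. For instance, $e^{-W-\ep|x|^2}dx$ satisfies, after normalization, a logarithmic Sobolev inequality for every nonnegative polynomial $W$ and every $\ep>0$. The upper bound in Theorem \ref{thm:count} does not involve the degree in its exponent, and it is attained by $V=|x|^p$, $p$ even, by the classical Weyl law.
\end{remark}

\begin{remark}
Both assumptions on $V$ matter. For $V=x^2(2+\sin x)$ on $\RR$, cut-offs around the wells show that $0\in\ess(H_V)$. In Appendix \ref{app:ex} we give a polynomial, unbounded from below, with $|\nabla V|\to\infty$ and $0\in\ess(H_V)$. We do not obtain a criterion for polynomials of that kind, nor an exact asymptotic formula for $N(\lambda)$.
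\end{remark}

We also work out a family of curved valleys. It contains, for $n=2$ and $l=1$, the Rosenbrock potential, a common test case for sampling algorithms.

\begin{theorem}\label{thm:example}
Let $V=(x_2-x_1^n)^2+b\,x_1^{2l}$ on $\RR^2$, with $b>0$ and integers $n\ge2$, $l\ge1$. Then
\[
\ess(H_V)=
\begin{cases}
[0,\infty),&2l<n,\\
[b^2,\infty),&2l=n,\\
\emptyset,&2l>n.
\end{cases}
\]
The measure $\nu$ satisfies a Poincar\'e inequality if and only if $2l\ge n$, and a logarithmic Sobolev inequality if and only if $l\ge n$.
\end{theorem}

In Section \ref{sec:inf} we fix the notation, describe $V$ near infinity and construct the vector field on which everything else depends. Section \ref{sec:hardy} derives from it a Hardy inequality. In Section \ref{sec:radial} the same vector field is used to analyse radial test functions. Theorems \ref{thm:ess}, \ref{thm:count} and \ref{thm:ineq} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:example} in Section \ref{sec:ex}. Two short appendices contain the input from resolution of singularities and the counterexample mentioned above.

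\section{Polynomials at Infinity}\label{sec:inf}

We write $r=|x|$, $\omega=x/|x|$, $\ang{x}=(1+|x|^2)^{1/2}$ and $m=\deg V$. A vector field $Y$ acts on functions by $Yf=Y\cdot\nabla f$. Its length $|Y|$ and its divergence $\dv Y$ are always the Euclidean ones. Set
\[
d\mu=e^{-2V}dx,\qquad \En(f,g)=\int\nabla f\cdot\nabla\bar g\,d\mu,\qquad \En(f)=\En(f,f).
\]
The operator $L$ is associated with the closure of $\En$ from $C_c^\infty(\RR^d)$. The substitution $u=e^{-V}f$ turns it into $H_V$, because $\nabla u+u\nabla V=e^{-V}\nabla f$. Unless otherwise indicated, norms and scalar products are those of $L^2(\mu)$.

\subsection{The Growth Exponent}\label{subs:growth}
For any real polynomial $V$, the function $v(R)=\min_{|x|=R}V$ is semialgebraic. It is therefore given by a convergent Puiseux series for large $R$, see \cite{BCR}. Choose $x_R$ with $|x_R|=R$ and $V(x_R)=v(R)$. Since $|\nabla V|\le C\ang{x}^m$, we have $V\le v(R)+C$ on the ball $B_R'$ with centre $x_R$ and radius $R^{-m}$. Hence
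\begin{equation}\label{eq:mass}
\mu(B_R'\cap\{r>R\})\ge cR^{-md}e^{-2v(R)}.
\end{equation}
If $V$ is unbounded from below, then $v(R)\le-cR^\gamma$ for some $\gamma>0$ and all large $R$, so that $\mu$ is infinite.

From now on, except in Appendix \ref{app:ex}, we assume $V\ge1$. The Puiseux expansion gives \eqref{eq:p}, as well as
\begin{equation}\label{eq:v}
V\ge c\ang{x}^p,\qquad v'(R)=(ap+o(1))R^{p-1}.
\end{equation}
Thus $\kappa=0$ for $p<1$, $\kappa=a$ for $p=1$, and $\kappa=\infty$ for $p>1$.

\subsection{Adapted Charts}
The next proposition is a consequence of Hironaka's theorem. Its use in analysis goes back to Atiyah \cite{At} and Bernstein--Gelfand \cite{BG}. We derive the form that we need in Appendix \ref{app:res}.

\begin{proposition}\label{prop:charts}
There are a compact smooth manifold $M$, a closed set $E\subset M$ and a diffeomorphism identifying $M\setminus E$ with $\RR^d$, with the following property. Every $q\in E$ is the centre of coordinates $y$, defined near the cube $[-1,1]^d$, in which $E=\{y_1\cdots y_k=0\}$ for some $k\ge1$ and, off $E$,
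\begin{equation}\label{eq:chart}
\begin{gathered}
r=|y|^{-\rho}a_1(y),\qquad V=|y|^{-\alpha}a_2(y),\\
dx=|y|^{\gamma}a_3(y)\,dy,\qquad \omega=\pm\tilde\omega(y).
\end{gathered}
\end{equation}
Here $\rho,\alpha,\gamma\in\mathbb Z^k$, all $\rho_i\ge1$, and $|y|^\alpha=\prod_{i\le k}|y_i|^{\alpha_i}$. The functions $a_1,a_2,a_3>0$ and $\tilde\omega$ are smooth on the closed cube, and the sign is locally constant off $E$.
\end{proposition}

We call such charts \emph{adapted}. Letting one coordinate $y_i$ tend to $0$ in $V\ge cr^p$, we find
\begin{equation}\label{eq:ratio}
\alpha_i\ge p\rho_i,\qquad i=1,\dots,k.
\end{equation}
Since $M$ is compact, every neighbourhood of $E$ contains a set $\{r\ge R\}$.

In an adapted chart we use the vector fields tangent to $E$, the b-vector fields of Melrose \cite{Me}. They are generated by
\[
Y_i=-y_i\partial_{y_i}\quad(i\le k),\qquad Y_i=\partial_{y_i}\quad(i>k).
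\]
By \eqref{eq:chart}, the quantities $Y_i\log r$, $Y_i\log V$, $Y_i\omega$ and $\dv Y_i$ are bounded for all $i$. For $i\le k$, more precisely,
\begin{equation}\label{eq:Yi}
\begin{gathered}
Y_i\log r=\rho_i+O(|y_i|),\qquad Y_i\log V=\alpha_i+O(|y_i|),\\
Y_i\omega=O(|y_i|).
\end{gathered}
\end{equation}
The Euclidean components of a vector field $Y$ are obtained by applying it to $x=r\omega$:
\begin{equation}\label{eq:length}
Y=r\big((Y\log r)\,\omega+Y\omega\big).
\end{equation}

\subsection{An Euler Field}
A homogeneous polynomial of degree $p$ satisfies $x\cdot\nabla V=pV$. In general $x\cdot\nabla V$ may change sign near infinity. We now show that a small modification of the field $x\cdot\nabla$ restores one half of Euler's identity. The inequality $|x||\nabla V|\ge cV$ near infinity, for $p>0$, is a classical consequence of curve selection. What matters here is that the divergence stays bounded.

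\begin{proposition}\label{prop:euler}
For every $\ep\in(0,1/2)$ there are a smooth vector field $X$ on $\RR^d$ and constants $R_\ep,C_\ep\ge1$ such that, on $\{r\ge R_\ep\}$,
\begin{enumerate}[(i)]
\item $|X-x|\le\ep r$;
\item $|\dv X|\le C_\ep$;
\item $(p-\ep)V\le XV\le C_\ep V$;
\item $XV\le(p+\ep)V$ at the points where $V\le\ep^{-1}r^p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q\in E$. In an adapted chart centred at $q$, choose $i\le k$ for which $p_q=\alpha_i/\rho_i$ is minimal, and put $X_q=\rho_i^{-1}Y_i$. By \eqref{eq:Yi} and \eqref{eq:length}, $q$ has a neighbourhood $U_q$ such that
\[
|X_q-x|\le\ep r,\qquad |X_q\log V-p_q|\le\ep\qquad\text{on }U_q\setminus E.
\]
We have $p_q\ge p$ by \eqref{eq:ratio}. If $p_q>p$, all the exponents $\alpha_j-p\rho_j$ are positive, so $V/r^p$ tends to infinity at $q$. In that case we shrink $U_q$ so that $V>\ep^{-1}r^p$ on $U_q\setminus E$.

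Cover $E$ by finitely many $U_q$, take nonnegative $\chi_q\in C_c^\infty(U_q)$ with $\sum\chi_q=1$ near $E$, and set $X=\sum\chi_qX_q$. Properties (i) and (iii) are preserved by convex combinations. So is (iv), because only charts with $p_q=p$ contribute at the points concerned. Finally,
\[
\dv X=\sum(\chi_q\dv X_q+X_q\chi_q)
\]
is bounded, since $X_q$ and $\chi_q$ are smooth across $E$.
\end{proof}

\section{Hardy Inequality}\label{sec:hardy}

Completing a square, as in the usual proof of Hardy's inequality, converts Proposition \ref{prop:euler} into a lower bound for $\En$. No second derivative of $V$ appears in it.

\begin{proposition}\label{prop:hardy}
Let $p>0$ and $\delta\in(0,1)$. There are a ball $B$ and a constant $C$ such that, for all $f$ in the form domain,
\begin{equation}\label{eq:hardy}
(1-\delta)p^2\int\frac{V^2}{\ang{x}^2}|f|^2d\mu\le\En(f)+C\int_B|f|^2d\mu.
\end{equation}
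\end{proposition}

\begin{proof}
By Fatou's lemma we may take $f\in C_c^\infty(\RR^d)$. Let $Z$ be a real vector field, smooth near $\supp f$. Expanding $\int|\nabla f-fZ|^2d\mu\ge0$ and integrating by parts, we obtain
\begin{equation}\label{eq:square}
\En(f)\ge\int\big(2ZV-|Z|^2-\dv Z\big)|f|^2d\mu.
\end{equation}
Take $Z=pVr^{-2}X$, with $X$ from Proposition \ref{prop:euler}. For $r\ge R_\ep$,
\begin{align*}
2ZV-|Z|^2&\ge\big(2p(p-\ep)-p^2(1+\ep)^2\big)\frac{V^2}{r^2},\\
|\dv Z|&=\frac{p}{r^2}\Big|XV-2V\frac{Xr}{r}+V\dv X\Big|\le C_\ep'\frac{V}{r^2}.
\end{align*}
Choose $\ep$ so small that the coefficient in the first line exceeds $(1-\delta/2)p^2$. Since $V\to\infty$, there is $R$ such that the bracket in \eqref{eq:square} is at least $(1-\delta)p^2V^2/r^2$ for $r>R$. This proves \eqref{eq:hardy}, with $C=0$, when $\supp f\subset\{r>R\}$.

For general $f$, take smooth real functions with $\chi_0^2+\chi_1^2=1$, where $\chi_0$ has compact support and $\supp\chi_1\subset\{r>R\}$. Then
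\[
\En(f)=\En(\chi_0f)+\En(\chi_1f)-\int\big(|\nabla\chi_0|^2+|\nabla\chi_1|^2\big)|f|^2d\mu.
\]
We drop the first term and apply the previous case to the second. All errors are supported in $\supp\chi_0$.
\end{proof}

\section{Radial Test Functions}\label{sec:radial}

Functions of $r$ alone detect the lowest valley of $V$, because $\mu$ concentrates there. We first use them to fill a half-line with spectrum. As in \cite{CL}, they will be approximate eigenfunctions only in a weak norm.

\begin{proposition}\label{prop:quasi}
If $p\le1$, then $[\kappa^2,\infty)\subset\sigma(L)$.
\end{proposition}

\begin{proof}
Fix $\xi\in\RR$ and put $z=\kappa+i\xi$. We show that $|z|^2\in\sigma(L)$. Let $0<\ep<1/(\kappa+2)$, take $X$ from Proposition \ref{prop:euler}, and set $Z=X/r$ and $\delta=\ep/C_\ep$. Fix $\chi\in C_c^\infty((1/4,4))$ with $0\le\chi\le1$ and $\chi=1$ near $[1/2,2]$. For large $R$ define
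\[
F_R=\exp\big(zr-\delta\ang{r-R}\big),\qquad f_R=\chi(r/R)F_R.
\]
Since $v(R)=\kappa R+o(R)$, \eqref{eq:mass} gives $\|f_R\|^2\ge e^{-o(R)}$. Consider the sets
\[
S=\{R/4\le r\le4R\},\qquad G=\{R/2\le r\le2R,\ V\le(\kappa+\delta)r\}.
\]
On $S$ we have $V\ge\kappa r-o(R)$. At a point of $S\setminus G$, either $|r-R|\ge R/2$ or $V>(\kappa+\delta)r$. In both cases $|F_R|^2e^{-2V}\le e^{-\delta R/2}$ if $R$ is large. Therefore, for every fixed $K$,
\begin{equation}\label{eq:tail}
\int_{S\setminus G}\ang{x}^K|F_R|^2d\mu=o(\|f_R\|^2),\qquad R\to\infty.
\end{equation}

For the rest of the proof, the constants in $O(\ep)$ depend only on $z$, while $R$ is large in terms of $\ep$. On $G$ we have
\[
\nabla f_R=(z+O(\ep))f_R\,\omega,\quad |Z-\omega|\le\ep,\quad |\dv Z|\le\ep,\quad ZV=\kappa+O(\ep).
\]
Only the last relation needs comment. If $p=1$, then $\kappa-o(1)\le V/r\le\kappa+\delta\le\ep^{-1}$ on $G$, and $|XV-V|\le\ep V$ by (iii) and (iv) of Proposition \ref{prop:euler}. If $p<1$, then $\kappa=0$ and $|ZV|\le C_\ep V/r\le C_\ep\delta=\ep$ on $G$.

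Define $w_1$ and $w_2$ by
\[
\nabla f_R=zf_RZ+w_1,\qquad Zf_R+(\dv Z-2ZV)f_R=(z-2\kappa)f_R+w_2.
\]
Both are supported in $S$. They are $O(\ep)|f_R|$ on $G$, and are bounded by a polynomial times $|F_R|$ on $S$. By \eqref{eq:tail}, $\|w_1\|+\|w_2\|=O(\ep)\|f_R\|$. Integrating by parts and using $z(2\kappa-z)=|z|^2$, we find for $g$ in the form domain
\[
\En(f_R,g)-|z|^2\ang{f_R,g}=\ang{w_1,\nabla g}-z\ang{w_2,g}.
\]
Consequently
\[
\big|\ang{(L-|z|^2)f_R,g}\big|\le O(\ep)\|f_R\|\,\|(L+1)^{1/2}g\|.
\]
If $|z|^2\notin\sigma(L)$, the choice $g=(L-|z|^2)^{-1}f_R$ yields $1\le C\ep$ with $C$ independent of $\ep$. This is impossible for small $\ep$.
\end{proof}

The second family of test functions lives on thin shells.

\begin{proposition}\label{prop:shells}
Let $p\ge1$. For all large $R$ there are $\lfloor R^p\rfloor$ nonzero real functions $f\in C_c^\infty(\{r>R\})$, with disjoint supports, such that
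\[
\En(f)\le CR^{2p-2}\|f\|^2.
\]
\end{proposition}

\begin{proof}
Set $w(t)=\int_{r=t}e^{-2V}dS$ and $T(t)=\mu(\{r>t\})$, so that $T'=-w$. We claim that
\begin{equation}\label{eq:hazard}
w(t)\asymp t^{p-1}T(t),\qquad t\to\infty.
\end{equation}
Take $X$ from Proposition \ref{prop:euler} with $\ep=1/4$. By the divergence theorem and \eqref{eq:v},
\[
\int_{r=t}(X\cdot\omega)e^{-2V}dS=\int_{r>t}(2XV-\dv X)\,d\mu.
\]
For large $t$ this gives $t\,w(t)\asymp\int_{r>t}V\,d\mu$. The last integral is at least $ct^pT(t)$. Splitting it at $V=3at^p$, we also see that it is at most
\[
3at^pT(t)+e^{-3at^p}\int Ve^{-V}dx\le Ct^pT(t),
\]
because $T(t)\ge e^{-(2a+o(1))t^p}$ by \eqref{eq:mass}. This proves \eqref{eq:hazard}.

Put $h=R^{1-p}$. By \eqref{eq:hazard}, $(\log T)'=O(h^{-1})$ on $[R,2R]$. Hence $T$, and then $w$, varies by a bounded factor on every subinterval of length $h$. Fix a nonzero real $\psi\in C_c^\infty((0,1))$. The functions $\psi((r-R)/h-j)$, $0\le j<\lfloor R^p\rfloor$, have the required properties.
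\end{proof}

\section{Proof of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:ess}]
Let $p\ge1$ and $\lambda\in\ess(L)$. Take a normalized sequence $f_j$, weakly convergent to $0$, with $\|(L-\lambda)f_j\|\to0$. Then $\En(f_j)\to\lambda$, and by Rellich's theorem $f_j\to0$ in $L^2$ on every ball. Proposition \ref{prop:hardy} gives
\[
\lambda\ge(1-\delta)p^2\liminf_{|x|\to\infty}\frac{V^2}{\ang{x}^2}=(1-\delta)p^2\kappa^2
\]
for every $\delta\in(0,1)$. Thus $\ess(L)$ is empty for $p>1$, and is contained in $[\kappa^2,\infty)$ for $p=1$. For $p<1$ this inclusion is trivial. The opposite inclusion follows from Proposition \ref{prop:quasi}, since a half-line has no isolated points.

It remains to identify $\liminf|\nabla V|$. By Proposition \ref{prop:euler},
\[
|\nabla V|\ge\frac{p-\ep}{1+\ep}\,\frac Vr\qquad\text{for }r\ge R_\ep,
\]
so $\liminf|\nabla V|\ge\kappa$ if $p\ge1$. For $p<1$ this is again trivial. Conversely, the function $V(x)-v(|x|)$ is nonnegative and vanishes at $x_R$. Hence $|\nabla V(x_R)|=|v'(R)|$ for large $R$, and by \eqref{eq:v} this tends to $\kappa$.
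\end{proof}

For Theorem \ref{thm:count} we return to $u=e^{-V}f$ and introduce the energy density
\[
e(u)=|\nabla u+u\nabla V|^2+\frac{V^2}{\ang{x}^2}|u|^2.
\]
For any vector field $Y$ we have $Yu=Y\cdot(\nabla u+u\nabla V)-(YV)u$. So, at every point,
\begin{equation}\label{eq:Yu}
|Y|\le\eta\ang{x},\quad |YV|\le\eta V\quad\Longrightarrow\quad |Yu|^2\le2\eta^2\ang{x}^2e(u).
\end{equation}

\begin{proposition}\label{prop:count}
Let $p>1$. There is $C$ such that, for every $\tau\ge1$, the inequality
\begin{equation}\label{eq:codim}
\int|u|^2dx\le C\tau^{-2}\int e(u)\,dx
\end{equation}
holds on a subspace of $C_c^\infty(\RR^d)$ of codimension at most $C\tau^{dp/(p-1)}$.
\end{proposition}

\begin{proof}
Put $\Lambda=\tau^{p/(p-1)}$. Cover $E$ by the open cubes of finitely many adapted charts, and the rest of $\RR^d$ by a Euclidean cube $B$. It suffices to prove \eqref{eq:codim} with both integrals restricted to one of these sets, after imposing $O(\Lambda^d)$ linear conditions.

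On $B$ we have $|\nabla u|^2\le Ce(u)$. We divide $B$ into $O(\tau^d)$ cubes of side at most $1/\tau$ and require $u$ to have mean zero on each. The Poincar\'e inequality gives the claim.

In an adapted chart, fix the signs of $y_1,\dots,y_k$ and use the coordinates $s_i=-\log|y_i|$ for $i\le k$ and $s_i=y_i$ for $i>k$. Then $Y_i=\partial_{s_i}$. Up to a null set, the region is the union of the cells
\[
K_n=\{n_i<s_i<n_i+1\text{ for }i\le k,\ |s_i|<1\text{ for }i>k\},\qquad n\in\mathbb N_0^k.
\]
On $K_n$ we have $\ang{x}\asymp r\asymp e^{\rho\cdot n}$ and $V\asymp e^{\alpha\cdot n}$, and the density $dx/ds$ varies by a bounded factor. All of this is uniform in $n$.

\emph{Step 1: the cells which need conditions.} If $V\ge\tau\ang{x}$ throughout $K_n$, then $|u|^2\le\tau^{-2}e(u)$ there. Call the remaining cells \emph{active}. They satisfy $(\alpha-\rho)\cdot n\le\log\tau+C$. Let
\[
I=\{i\le k:\alpha_i=p\rho_i\},\qquad n'=\sum_{i\le k,\ i\notin I}n_i,\qquad\Lambda_n=\tau e^{\rho\cdot n}.
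\]
By \eqref{eq:ratio}, there is $\theta>0$ with $(\alpha-\rho)\cdot n\ge(p-1)(\rho\cdot n+\theta n')$. Thus there are $O((1+\log\tau)^k)$ active cells, and for each of them
\begin{equation}\label{eq:active}
\Lambda_n\le C\Lambda e^{-\theta n'}.
\end{equation}

\emph{Step 2: one active cell.} If $|I|\le1$, set $i=1$, $Y=Y_1$ and $\eta_n=1$. If $|I|\ge2$, choose $j\in I$ with $n_j$ maximal, then $i\in I\setminus\{j\}$ with $n_i$ maximal, and set
\[
Y=\rho_jY_i-\rho_iY_j,\qquad\eta_n=e^{-n_i}.
\]
In the latter case the constant terms in \eqref{eq:Yi} cancel, so $Y\log r$, $Y\log V$ and $Y\omega$ are $O(\eta_n)$ on $K_n$. In both cases, \eqref{eq:length} and \eqref{eq:Yu} give on $K_n$
\begin{equation}\label{eq:cell}
\frac{|Yu|^2}{(\eta_n\Lambda_n)^2}+\sum_{l\ne i}\frac{|Y_lu|^2}{\Lambda_n^2}\le C\tau^{-2}e(u).
\end{equation}
The fields $Y$ and $Y_l$, $l\ne i$, are constant in the coordinates $s$, and they form a basis taken from a finite list. Tile the $s$-space by translates of the parallelepiped spanned by $(\eta_n\Lambda_n)^{-1}Y$ and the $\Lambda_n^{-1}Y_l$. At most
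\[
C(\Lambda_n^{d-1}+\eta_n\Lambda_n^d)
\]
tiles meet $K_n$. We require $\int u\,ds=0$ on each intersection. These intersections are convex, and an affine map takes each of them into the unit cube. On a convex set, the Poincar\'e constant is bounded in terms of the diameter alone \cite{PW,Be}. Together with \eqref{eq:cell}, this proves \eqref{eq:codim} on $K_n$.

\emph{Step 3: the number of conditions.} All sums are over active cells. By Step 1,
\[
\sum\Lambda_n^{d-1}\le C\Lambda^{d-1}(1+\log\tau)^k\le C\Lambda^d.
\]
If $I$ is empty, $\sum\eta_n\Lambda_n^d\le C\Lambda^d$ follows at once from \eqref{eq:active}. Otherwise fix $j\in I$, and consider the cells for which $n_j=\max_{i\in I}n_i$. We sum first over $n_j$, with the other indices fixed. Then $\eta_n$ is constant and $\Lambda_n$ grows geometrically, so by \eqref{eq:active} the sum is at most
\[
C\Lambda^d\exp\Big(-d\theta n'-\max_{i\in I\setminus\{j\}}n_i\Big),
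\]
where an empty maximum is zero. This is summable over the other indices, with sum $O(\Lambda^d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By Propositions \ref{prop:hardy} and \ref{prop:count}, there is $C_0\ge1$ such that
\[
\|f\|^2\le C_0\tau^{-2}\big(\En(f)+\|f\|^2\big)
\]
on a subspace of $C_c^\infty(\RR^d)$ of codimension $O(\tau^{dp/(p-1)})$. For $\tau^2=C_0(\lambda+1)$ this reads $\En(f)\ge\lambda\|f\|^2$, and the min-max principle gives the upper bound. The lower bound follows from the min-max principle and Proposition \ref{prop:shells}, with $R$ a small multiple of $\lambda^{1/(2p-2)}$.
\end{proof}

For Theorem \ref{thm:ineq} we use the defective logarithmic Sobolev inequality
\begin{equation}\label{eq:ls}
\int f^2\log f^2\,d\mu\le\tau\En(f)+\beta,\qquad\|f\|=1,
\end{equation}
where $f\in C_c^\infty(\RR^d)$ is real. Replacing $\mu$ by $\nu$ only changes $\beta$. We need two standard facts.
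\begin{enumerate}[(a)]
\item The inequality in Theorem \ref{thm:ineq}(ii) holds if and only if $\nu$ satisfies a Poincar\'e inequality and \eqref{eq:ls} holds for some $\tau$ and $\beta$; see \cite[Proposition 5.1.3]{BGL}.
\item If $e^{-tL}$ is ultracontractive, then for every $\tau>0$, \eqref{eq:ls} holds with some $\beta$. Conversely, if there are $C,K>0$ such that \eqref{eq:ls} holds with $\beta=C\tau^{-K}$ for all $\tau\in(0,1]$, then $e^{-tL}$ is ultracontractive; see \cite[Sections 2.2 and 2.3]{Da}.
\end{enumerate}
The passage from a weighted bound to \eqref{eq:ls} follows the method of Rosen \cite{Ro} and of Hebisch and Zegarli\'nski \cite{HZ}. It is arranged so that no bound on $\int|\nabla V|^2f^2d\mu$ is required.

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
Since $\mu$ is finite, the kernel of $L$ consists of the constants. The Poincar\'e inequality is therefore equivalent to $0\notin\ess(L)$, and (i) follows from Theorem \ref{thm:ess}.

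We turn to necessity in (ii) and (iii). In both cases $p\ge1$. For (ii) this follows from (a) and (i). For (iii), an ultracontractive semigroup on a finite measure space is Hilbert--Schmidt, and Theorem \ref{thm:ess} applies. Let $f$ be a normalized function from Proposition \ref{prop:shells}. By Jensen's inequality and \eqref{eq:v},
\[
\int f^2\log f^2\,d\mu\ge-\log\mu(\supp f)\ge cR^p.
\]
So \eqref{eq:ls} implies $cR^p\le C\tau R^{2p-2}+\beta$ for all large $R$, with $c,C$ independent of $\tau$ and $\beta$. This forces $p\ge2$. If $\tau$ can be taken arbitrarily small, it forces $p>2$.

For sufficiency, let $p\ge2$, $\|f\|=1$ and $u=e^{-V}f$. Put $w=\ang{x}^{-m}u$. From $\nabla u=e^{-V}\nabla f-u\nabla V$ we get
\[
\|w\|_{H^1(\RR^d)}^2\le C(1+\En(f)).
\]
Fix $q>2$ such that $H^1(\RR^d)\subset L^q(\RR^d)$. Jensen's inequality for the probability measure $u^2dx$ gives
\[
\frac{q-2}{2}\int u^2\log u^2\,dx\le\log\int|w|^qdx+mq\int u^2\log\ang{x}\,dx.
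\]
Now $\log f^2=\log u^2+2V$ and $\log\ang{x}\le CV$. Hence
\begin{equation}\label{eq:entropy}
\int f^2\log f^2\,d\mu\le C\log(2+\En(f))+C\int Vf^2d\mu.
\end{equation}
As $p\ge2$, we have $V\le CV^2/\ang{x}^2$. Then \eqref{eq:hardy} and \eqref{eq:entropy} give \eqref{eq:ls}, and (ii) follows from (a) and (i).

If $p>2$, then for $\tau\in(0,1]$
\[
V\le\tau\frac{V^2}{\ang{x}^2}+C\tau^{-p/(p-2)}.
\]
Indeed, where $V<\ang{x}^2/\tau$ we have $\ang{x}^{p-2}\le C/\tau$ by \eqref{eq:v}. Moreover $\log(2+\En(f))\le\tau\En(f)+C/\tau$. After rescaling $\tau$, \eqref{eq:hardy} and \eqref{eq:entropy} give \eqref{eq:ls} with $\beta=C\tau^{-p/(p-2)}$, and (iii) follows from (b).
\end{proof}

\section{An example: the Rosenbrock potentials}\label{sec:ex}

Let $V=t^2+b\,x_1^{2l}$, where $t=x_2-x_1^n$. By Theorems \ref{thm:ess} and \ref{thm:ineq}, we only have to find the leading term in \eqref{eq:p}.

\begin{proof}[Proof of Theorem \ref{thm:example}]
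The function $e^{-2V}$ is integrable, since $dx_1dx_2=dx_1dt$. Suppose first that $l<n$. On the curve $t=0$ we have $|x|\sim|x_1|^n$, and so $V\sim b|x|^{2l/n}$. Conversely, let $|x|=R$ and $V(x)\le2bR^{2l/n}$. Then $|t|=O(R^{l/n})$ and $|x_1|=O(R^{1/n})$ are both $o(R)$. Hence $|x_1|^n=(1+o(1))R$ and $V(x)\ge(b+o(1))R^{2l/n}$. We conclude that $p=2l/n<2$ and $a=b$.

If $l\ge n$, then $|x|\le|x_1|+|t|+|x_1|^n\le C(1+V^{1/2})$, while $V(0,R)=R^2$. Thus $p=2$, and all the assertions follow.
\end{proof}

\begin{remark}
Take $n=2$ and $l=1$. On the parabola $t=b/2$ one computes
\[
\nabla V=(0,b),\qquad|\nabla V|^2-\Delta V=b^2-2-8x_1^2.
\]
The potential of $H_V$ tends to $-\infty$ there, yet the essential spectrum starts exactly at $|\nabla V|^2=b^2$. On the parabola $t=x_1^2/2$, both $x\cdot\nabla V$ and the smallest eigenvalue of the Hessian tend to $-\infty$. So the conditions on $x\cdot\nabla V$ and on the Hessian recalled in the Introduction fail for this potential.
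\end{remark}

\appendix

\section{Resolution of singularities at infinity}\label{app:res}

We use Hironaka's theorem \cite{Hi} in the following form, see \cite[Theorem 3.21]{Ko}. Let $\Sigma$ be a hypersurface in a smooth projective variety over $\RR$. Then there is a birational morphism $\pi$ onto that variety from a smooth projective variety $\mathcal M$ over $\RR$, which is an isomorphism over the complement of $\Sigma$, such that $\mathcal D=\pi^{-1}(\Sigma)$ has simple normal crossings. This means that the components of $\mathcal D$ through any point are cut out by distinct members of a regular system of parameters at that point.

\begin{proof}[Proof of Proposition \ref{prop:charts}]
Let $\Sigma\subset\mathbb P^d_\RR$ be the union of the hyperplane at infinity and the closure of $\{V=0\}$. Let $M$ and $E$ be the sets of real points of $\mathcal M$ and $\mathcal D$. Then $M$ is a compact real-analytic manifold. Since $V\ge1$ on $\RR^d$, the real points of $\Sigma$ are exactly the real points at infinity. Therefore $\pi$ maps $M\setminus E$ diffeomorphically onto $\RR^d$.

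Let $q\in E$, and choose regular parameters $y_1,\dots,y_d$ at $q$ with $\mathcal D=\{y_1\cdots y_k=0\}$. They are real-analytic coordinates on $M$. Choose $j$ such that the $j$-th homogeneous coordinate of $\pi(q)$ is nonzero. Then $1/x_j$ and $x/x_j$ are regular at $q$. Near $q$, the rational functions $1/x_j$ and $V$ and the rational form $dx_1\wedge\dots\wedge dx_d$ have neither zeros nor poles off $\mathcal D$. The local ring at $q$ is factorial, so each of them is a monomial in $y_1,\dots,y_k$, with integer exponents, times a unit (times $dy_1\wedge\dots\wedge dy_d$ in the last case). The function $1/x_j$ vanishes on every real hypersurface $\{y_i=0\}$, $i\le k$, so its exponents $\rho_i$ are positive. Finally,
\[
r=|x_j|\,|x/x_j|,\qquad\omega=\operatorname{sgn}(x_j)\frac{x/x_j}{|x/x_j|},\qquad|x/x_j|\ge1.
\]
A dilation of the coordinates gives \eqref{eq:chart} on the unit cube.
\end{proof}

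\section{A potential unbounded from below}\label{app:ex}

On $\RR^3$ put
\[
T=1+x_3^2,\qquad A=T^2(1+T^8x_1^4),\qquad V=x_1x_3+\tfrac12Ax_2^2.
\]

\begin{proposition}
For this polynomial, $|\nabla V(x)|\to\infty$ as $|x|\to\infty$, and $0\in\ess(H_V)$.
\end{proposition}

\begin{proof}
We have $|\partial_1A|\le4T^2A$ and $|\partial_3A|\le10A$, so $|\nabla A|\le14A^2$. If $|\nabla V(x)|\le K$, then $|x_2|\le K/A\le K$. The other two components of $\nabla V$ then give $|x_1|,|x_3|\le K+7K^2$. This proves the first claim.

Let $\psi\in C_c^\infty((-1,1))$ be equal to $1$ near $0$, and set
\[
f_R=\psi(Rx_1)\,\psi(x_3/R-3).
\]
Cutting off in $x_2$ shows that $f_R$ lies in the form domain. On its support $x_3\asymp R$ and $|x_1x_3|\le4$, so that
\[
\int e^{-2V}dx_2\asymp A^{-1/2}\asymp R^{-2}(1+R^{16}x_1^4)^{-1/2}.
\]
It follows that $\|f_R\|^2\asymp R^{-5}$ and $\|\partial_3f_R\|^2=O(R^{-7})$. On the support of $\partial_1f_R$ we have $|x_1|\asymp R^{-1}$, which gives $\|\partial_1f_R\|^2=O(R^{-6})$. Hence $\En(f_R)/\|f_R\|^2\to0$. The supports are disjoint for $R=4^j$, and the min-max principle proves the second claim.
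\end{proof}

\end{document}
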